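\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\cb}{\overline{\chi}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\WD}{\mathrm{WD}}
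\newcommand{\LJ}{\mathrm{LJ}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sm}{\mathrm{sm}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[Local-global compatibility on every Newton stratum]{Local-global compatibility for the Igusa varieties of every Newton stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Galois representations occur in the Hida theory of the Igusa variety attached to an arbitrary Newton stratum of a simple unitary Shimura variety. Every mod $p$ or $p$-adic eigensystem that occurs has a stable flag at $p$. The shape of the flag is that of the Newton polygon, and its determinants are given by the central character. Under Taylor--Wiles and genericity hypotheses we prove the converse: every such flag is accounted for. This establishes a form of the local-global compatibility proposed by Howe, including non-classical and torsion eigensystems. We also identify the Hecke algebra of the Igusa variety, up to nilpotents, with that of a parabolic ordinary part of completed cohomology, and we compute its dimension.
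\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. In \cite{How}, Howe studied functions on the Igusa variety over the ordinary locus of the modular curve. He showed that the characters of $\Q_p^\times$ occurring in the ordinary part of the eigenspace of a classical cusp form are exactly the characters contained in its local Galois representation. He went on to suggest \cite[\S8.4]{How} that the Igusa variety of any Newton stratum $b$ should likewise detect whether the local Galois representation factors through the parabolic defined by the slopes of $b$. He also asked for versions covering non-classical and mod $p$ eigensystems. To our knowledge, the literature on functions on Igusa varieties has so far treated only $\mu$-ordinary and basic strata (see \cite[\S8.2]{How} and \cite{GvHH}).

In this work we prove such a criterion for all Newton strata of the simple Shimura varieties of Kottwitz \cite{Kot}, in any rank and signature, and for both mod $p$ and $p$-adic eigensystems. Theorem \ref{main.flag} says that the eigensystems which occur are reducible in the predicted way. Theorem \ref{main.converse} is the converse. The converse rests on a description of the Hecke algebra of the Igusa variety, given in Theorems \ref{main.JL} and \ref{main.fern}.

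\subsection{The ordinary part}\label{ss.intro-setup}
Let $\Sh$ be a compact unitary Shimura variety attached to a division algebra $\cD$ of degree $n\geq 2$ over a CM field $F$. We assume that $F$ is the compositum of a totally real field $F^+$ in which $p$ is inert and an imaginary quadratic field in which $p$ splits; the full setup is in \S\ref{ss.shimura}. Fix $w\mid p$, and put $L=F_w$ and $f=[L:\Q_p]$.

A Newton stratum $b$ corresponds to a $p$-divisible group $\mathbb{X}=\mathbb{X}_1\oplus\cdots\oplus\mathbb{X}_r$ with $\cO_L$-action, where the $\mathbb{X}_i$ are isoclinic of strictly decreasing slopes. Write $fn_i$ for the height of $\mathbb{X}_i$, and let $P=MN\leq\GL_n(L)$ be the block upper triangular parabolic of type $(n_1,\ldots,n_r)$. The group $J$ of self-quasi-isogenies of $\mathbb{X}$ is an inner form of $M$. Both groups have center $Z=(L^\times)^r$.

Fix a tame level $K^p$. Mantovan's Igusa variety is a tower $Y=\varprojlim Y_K$ of smooth affine varieties over $\Fpb$ of some dimension $d$, indexed by small compact open subgroups $K\leq J$. We study
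\[ \Pi_b:=\Hom_{\mathrm{cts}}\Big(\varprojlim_K H^d_c(Y_K,\Z_p),\,\Z_p\Big). \]
This is the unit ball of an admissible Banach representation of $J$. Up to a twist, its reduction mod $p$ is the ordinary part of the space of functions $\cO(Y)$ for an operator generalizing $U_p$ (Proposition \ref{prop.cofree} and Lemma \ref{lem.volume}).

\begin{remark}
Howe formulates his proposal using coinvariants for a unipotent group, and he identifies these with the ordinary part for the modular curve. Unless $b$ is basic or has slopes $0$ and $1$, these coinvariants vanish (Remark \ref{rem.coinvariants}). We therefore generalize the ordinary part instead.
\end{remark}

Let $\T_b$ be the completed algebra of operators on $\Pi_b$ generated by $Z$ and the unramified Hecke operators. A \emph{point} of $\T_b$ is a continuous homomorphism to $\Qpb$ or $\Fpb$. It determines a character $\chi=(\chi_1,\ldots,\chi_r)$ of $Z$, and we view each $\chi_i$ as a character of $G_L$ by class field theory.

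\subsection{Local-global compatibility}
Let $\epsilon$ be the cyclotomic character, and put $m_i=n_1+\cdots+n_i$ and $e_i=\binom{m_i}{2}-\binom{m_{i-1}}{2}$.

\begin{definition}
Let $\rho$ be an $n$-dimensional representation of $G_F$. The pair $(\rho,\chi)$ is \emph{flagged} if $\rho|_{G_L}$ has a stable filtration $0=\Fil_0\subset\cdots\subset\Fil_r=\rho$ with
\[ \dim\gr_i=n_i \quad\text{and}\quad \det\gr_i=\chi_i\,\epsilon^{-e_i}\qquad(1\leq i\leq r). \]
\end{definition}

\begin{maintheorem}\label{main.flag}
Every point of $\T_b$ has an associated semisimple representation $\rho$ of $G_F$, and the pair $(\rho,\chi)$ is flagged.
\end{maintheorem}

We accordingly write points as pairs $(\rho,\chi)$. The converse uses three standard conditions.
\begin{itemize}
\item A mod $p$ representation of $G_F$ is \emph{decomposed generic} \cite{CS17} if there is a prime $\ell\neq p$, totally split in $F$, such that at each place over $\ell$ it is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\notin\{1,\ell\}$ for $i\neq j$.
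\item A mod $p$ representation of $G_L$ is \emph{generic} if its Jordan--H\"older factors $\alpha_i$ are pairwise non-isomorphic and $\alpha_i\not\cong\alpha_j\otimes\epsilon$ for all $i,j$.
\item A $p$-adic representation of $G_F$ has \emph{discrete type} if, at each place where $\cD$ is non-split, it lies on an irreducible component of the local lifting ring that contains the parameter of an essentially square-integrable representation.
\end{itemize}

\begin{maintheorem}\label{main.converse}
Suppose $p>2(n+1)$. Let $\rho_0$ be the Galois representation attached to a cohomological automorphic form on $\Sh$, and let $\rb$ be its reduction. Assume:
\begin{itemize}
\item[(i)] $\rb|_{G_{F(\zeta_p)}}$ is irreducible and $\rb$ is decomposed generic;
\item[(ii)] $\rho_0|_{G_L}$ is potentially diagonalizable, and $\rho_0$ ramifies only at places split over $F^+$.
\end{itemize}
Then the following hold for every Newton stratum $b$.
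\begin{enumerate}
\item A pair $(\rb,\cb)$ is the eigensystem of a non-zero vector of $\Pi_b\otimes\Fpb$, for some tame level, if and only if it is flagged.
\item Suppose also that $\rb|_{G_L}$ is generic. Let $\rho$ be any lift of $\rb$ to $\Qpb$ of discrete type with $\rho^c\cong\rho^\vee\otimes\epsilon^{1-n}$, ramified at finitely many places, all split over $F^+$. Then $(\rho,\chi)$ is a point of $\T_b$, for some tame level, if and only if it is flagged.
\end{enumerate}
\end{maintheorem}

In (2) there is no $p$-adic Hodge theoretic condition on $\rho$ or on the flag. If $\rho|_{G_L}$ has several stable flags, each gives a point, so the theorem contains a companion form statement for every stratum. Potential diagonalizability holds, for example, for forms of trivial weight and level prime to $p$.

\begin{example}
On the Shimura varieties of Harris and Taylor, the non-basic strata have types $(m,n-m)$ for $0<m<n$. For $\rb$ as in Theorem \ref{main.converse}, the Igusa variety of type $(m,n-m)$ sees $\rb$ if and only if $\rb|_{G_L}$ has a subrepresentation of dimension $m$. The action of $Z$ records the determinants of all such subrepresentations. In particular, $\rb|_{G_L}$ is irreducible if and only if $\rb$ occurs only on the basic stratum.
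\end{example}

\begin{remark}
Part (2) describes the spectrum of $\T_b$. When $J$ is a torus, the dual of $\Pi_b$ is a finite faithful $\T_b$-module, so every $p$-adic point has an eigenvector. For general $J$ we compute the smooth vectors (Proposition \ref{prop.smooth}), but we do not prove that every $p$-adic point has an eigenvector. Nor do we address Howe's further suggestion that eigenspaces can be built from local Shimura varieties.
\end{remark}

\subsection{The Hecke algebra}
Let $\fm$ be the maximal ideal of the unramified Hecke algebra attached to a semisimple representation $\rb$. Let $\T_{P,\fm}$ be the algebra generated as above on Emerton's $P$-ordinary part of the completed cohomology of $\Sh$, localized at $\fm$.

\begin{maintheorem}\label{main.JL}
If $\rb$ is decomposed generic, there is an isomorphism $\T_{b,\fm}^\red\cong\T_{P,\fm}^\red$ matching Hecke operators and elements of $Z$. In particular, $\T_{b,\fm}^\red$ depends on $b$ only through $(n_1,\ldots,n_r)$.
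\end{maintheorem}

Put $d_P=f\sum_i n_i(n_i+1)/2$, the dimension of a Borel subgroup of $J$ over $\Qpb$.

\begin{maintheorem}[Theorem \ref{thm.fern}]\label{main.fern}
Suppose $p>n$ and that $\rb$ is irreducible and decomposed generic. Then every irreducible component of $\Spec\T_{b,\fm}[1/p]$ has dimension $d_P$, and is an irreducible component of the space of flagged polarized deformations of $\rb$.
\end{maintheorem}

Thus Igusa varieties give, for these groups, a geometric construction of the big parabolic eigenvarieties asked for by Loeffler \cite{Loe}, with the expected dimension.

\subsubsection{}
We sketch the proofs. We compare $p$-adic \'etale, rigid and $\ell$-adic cohomology to convert Shin's formula \cite{Shi} into a formula for the smooth vectors of $\Pi_b$. This formula holds only in a Grothendieck group, and we do not know that Hecke operators act semisimply. A uniform bound on automorphic multiplicities nevertheless shows that classical points are dense, and Theorem \ref{main.flag} follows. Shin's formula sees only representations of $M$ that transfer to $J$. For Theorem \ref{main.JL} we show that the supercuspidal ones are already dense, by a congruence argument of Scholze \cite{Sch} (see also \cite{EP}).

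Theorem \ref{main.JL} places crystalline points on $\T_b$, although they usually contribute no locally algebraic vectors to $\Pi_b$. This lets us run an infinite fern argument inside the Levi subgroup, which gives Theorem \ref{main.fern}. For Theorem \ref{main.converse} it then suffices to find one classical point on each relevant component of the flagged deformation space.

\begin{remark}
The infinite fern is due to Gouv\^ea--Mazur \cite{GM} and, in higher rank, to Chenevier \cite{Che11}, Hellmann--Margerin--Schraen \cite{HMS} and Hernandez--Schraen \cite{HS}. These works concern the case $P=\GL_n$, and our tangent space computation follows \cite{HS}. The method for finding a classical point on each component is due to B\"ockle \cite{Boc} and Allen \cite{All19}. For $P$ a Borel subgroup of a definite unitary group, ordinary $R=\T$ theorems and companion forms are in \cite{Ger,GG}. Parabolic ordinary Hecke algebras of definite groups are studied in \cite{BD,Lee}. For Igusa curves, the link between Hida theory and the Cartier operator is classical; see \cite{Cai}.
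\end{remark}

\subsection{Outline}
In \S\ref{s.prelim} we fix normalizations and collect the automorphic and $p$-adic Hodge theoretic inputs. In \S\ref{s.igusa} we study $\Pi_b$ and prove Theorem \ref{main.flag}. Theorems \ref{main.JL}, \ref{main.fern} and \ref{main.converse} are proved in \S\ref{s.ord}, \S\ref{s.fern} and \S\ref{s.converse}, respectively.

\section{Preliminaries, notation, and normalizations}\label{s.prelim}

\subsection{Notation}
We fix isomorphisms $\Qpb\cong\mathbb{C}\cong\overline{\Q}_\ell$ for some $\ell\neq p$. The letter $\tau$ runs over the embeddings $L\to\Qpb$. A character is \emph{unitary} if it takes values in $\overline{\Z}_p^\times$.

Class field theory sends uniformizers to geometric Frobenius elements, and $\epsilon$ has Hodge--Tate weight $-1$. Thus $\epsilon(x)=|x|\prod_\tau\tau(x)$. A unitary character $\psi(x)\prod_\tau\tau(x)^{a_\tau}$ of $L^\times$ with $\psi$ smooth has $\tau$-weight $-a_\tau$ and Weil--Deligne representation $\psi$.

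We write $B=TN_B$ for the upper triangular Borel subgroup of $\GL_n(L)$, $\overline{N}$ for the opposite of $N$, and $\delta_P$, $\delta_B$ for the modulus characters. Jacquet modules $\pi_N$ are unnormalized. For an admissible smooth representation $\pi$ of $\GL_n(L)$ over $\Qpb$, we let $\Ord(\pi)$ be the summand of $\pi_N\otimes\delta_P^{-1}$ on which the generalized eigencharacters of $Z$ are unitary.

\subsection{Simple Shimura varieties}\label{ss.shimura}
\subsubsection{}
Let $F=EF^+$ with $E$ imaginary quadratic, $p$ split in $E$, and $p$ inert in $F^+$. Let $\cD$ be a central division algebra of dimension $n^2$ over $F$ with a positive involution of the second kind. We assume that $\cD$ is split over $p$, and that at every finite place it is either split or a division algebra. Let $G/\Q$ be the similitude group of a skew-Hermitian form on the $\cD$-module $\cD$. We assume that $G$ is quasi-split at every prime that does not split in $E$. Let $G_1$ be the kernel of the similitude character. Then $G(\Q_p)=\Q_p^\times\times\GL_n(L)$, where the second factor is $G_1(\Q_p)$.

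A tame level consists of a neat compact open subgroup $K^p\leq G(\A_f^p)$ and a finite set of primes $S\ni p$ outside which $F$ is unramified and $K^p$ is hyperspecial. Let $\HH^S$ be the tensor product over $\Z_p$ of the spherical Hecke algebras of $G_1(\Q_\ell)$, for $\ell\notin S$ split in $E$. Each place $v$ of $F$ over such an $\ell$ gives the usual operators $T_{v,j}\in\HH^S$. A semisimple representation $\rho$ of $G_{F,S}$ is \emph{associated} to a character $\theta$ of $\HH^S$ if geometric Frobenius at each such $v$ has characteristic polynomial $\sum_j(-1)^jq_v^{j(j-1)/2}\theta(T_{v,j})X^{n-j}$. We put $\HH=\HH^S[Z]$.

\subsubsection{}
For $K\leq\GL_n(L)$ compact open, let $\Sh_K$ be the PEL moduli space of level $K^p\times\Z_p^\times\times K$. Its complex points are a disjoint union of adelic locally symmetric spaces for $G_1$. The number of these spaces and their tame levels do not depend on $K$. For a dominant weight $\lambda=(\lambda_{\tau,1}\geq\cdots\geq\lambda_{\tau,n})_\tau$ with algebraic representation $V_\lambda$, put
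\[ H^i_\lambda=\varinjlim_K H^i(\Sh_K(\mathbb{C}),V_\lambda^\vee),\qquad [H_\lambda]=\sum_i(-1)^i[H^i_\lambda]. \]
By Matsushima's formula, $H^i_\lambda$ is semisimple under $\HH^S\times\GL_n(L)$.

The next statement combines base change and descent (\cite[Theorems A.4.1, A.5.2]{CL}; see also \cite[\S VI.2]{HT}), the Jacquet--Langlands correspondence \cite{Bad08}, and local-global compatibility (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car12,Car14}).

\begin{theorem}\label{thm.BC}\hfill
\begin{enumerate}
\item Each eigensystem $\theta$ in $H^*_\lambda$ comes from a unique conjugate self-dual discrete automorphic representation $\pi$ of $\GL_n(\A_F)$, and $H^i_\lambda[\theta]$ is a multiple of $\pi_w$. There is a representation $\rho$ associated to $\theta$. Its restriction to $G_L$ is de Rham with weights $k_{\tau,j}=j-1-\lambda_{\tau,j}$, and $\WD(\rho|_{G_L})$ and $\rec(\pi_w\otimes|\det|^{(1-n)/2})$ have the same semisimplification.
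\item If $\rho$ is irreducible, then $\pi$ is cuspidal, and it is essentially square-integrable wherever $\cD$ is non-split. In this case local-global compatibility holds at all finite places up to Frobenius semisimplification.
\item Conversely, a regular algebraic conjugate self-dual cuspidal $\pi$ that is essentially square-integrable wherever $\cD$ is non-split occurs in some $H^*_\lambda$, for some tame level.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem.mult}
Write the $\theta$-part of $[H_0]$ as $m_\theta[\pi_w]$. After shrinking $K^p$ at the primes of $S$, the integers $m_\theta$ are bounded independently of $\theta$.
\end{lemma}
\begin{proof}
Let $K_S$ be the component of $K^p$ at $S\setminus\{p\}$. If $K_S$ is small enough, the indicator function of $K_S\cap G_1$ has a matching function $\phi_S$ for base change to $(\cD^{\mathrm{op}})^\times$ \cite[Proposition 3.1.7]{Lab}. The tame levels of the pieces of $\Sh_K$ are conjugate under $G(\A_f^p)$, so they have the same stable orbital integrals.

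Let $h\in\HH^S\otimes C_c^\infty(\GL_n(L))$. By the base change identity \cite[Theorem A.3.1]{CL}, the trace of $h$ on $[H_0]$ is a fixed constant times the twisted trace of $h\,\phi_S\,\phi_\infty$ on the automorphic forms of $(\cD^{\mathrm{op}})^\times$. Here $\phi_\infty$ is a Lefschetz function. By multiplicity one \cite{Bad08}, $|m_\theta|$ is therefore a fixed constant times the absolute value of the twisted trace of $\phi_S\phi_\infty$ on a single irreducible unitary representation. The archimedean factor is bounded, since there are finitely many cohomological representations. The factor at $S$ is at most $\|\phi_S\|_{L^1}$ times the dimension of the invariants under a compact open subgroup depending only on $\phi_S$. This dimension is bounded by uniform admissibility \cite{Ber}.
\end{proof}

\subsection{Low subrepresentations}
Let $V$ be a de Rham representation of $G_L$ with weights $k_{\tau,1}<k_{\tau,2}<\cdots$. We call an $m$-dimensional subrepresentation \emph{low} if its $\tau$-weights are $k_{\tau,1},\ldots,k_{\tau,m}$ for every $\tau$. Put $h_m=\sum_\tau\sum_{j\leq m}k_{\tau,j}$. Let $s_1\leq s_2\leq\cdots$ be the \emph{slopes} of $V$, that is, the $p$-adic valuations of the eigenvalues of a geometric Frobenius on $\WD(V)$.

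\begin{lemma}\label{lem.low}\hfill
\begin{enumerate}
\item We have $s_1+\cdots+s_m\geq h_m$, with equality if and only if $V$ has a low subrepresentation of dimension $m$. In that case $s_m<s_{m+1}$, and the subrepresentation corresponds to the part of $\WD(V)$ of slope at most $s_m$. In particular, low subrepresentations are unique and nested.
\item Suppose $V$ and $V'$ lie on the same irreducible component of a crystalline lifting ring. If $V$ has a low subrepresentation of dimension $m$, then so does $V'$, and their determinants have the same reduction.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The part of $D_{\mathrm{pst}}(V)$ of slope at most $s$ is stable under Frobenius, monodromy and Galois. Weak admissibility gives the inequality at the breaks of the Newton polygon, and convexity of $m\mapsto h_m$ gives it everywhere. If equality holds at $m$, then
\[ s_m\leq h_m-h_{m-1}<h_{m+1}-h_m\leq s_{m+1}. \]
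The part of slope at most $s_m$ then has rank $m$. The sum of its Hodge weights is at least $h_m$, and it is at most $h_m$ by weak admissibility. So this part is admissible and has the lowest weights. Conversely, the slopes of a low subrepresentation sum to $h_m$.

(2) Let $a$ be $p^{-h_m}$ times the trace of Frobenius on $\wedge^m\WD$. This is a function on the generic fiber of the component \cite[Theorem 2.5.5]{Kis}. By (1), it is integral at every point, and it is a unit exactly where a low subrepresentation exists. By \cite[Proposition 7.3.6]{dJ}, $a$ lies in the normalization of the component, which is a local ring. After enlarging the coefficients, the reduction of $a$ is thus constant. Finally, the determinant of a low subrepresentation is determined on $\cO_L^\times$ by the weights, and its value at $p$ is congruent to $a$.
\end{proof}

\begin{definition}
A pair $(\rho,\chi)$ is \emph{$P$-ordinary of weight $\lambda$} if $\rho$ comes from an eigensystem in $H^*_\lambda$ and $\chi=\psi\cdot\lambda|_Z$ is unitary, where $\psi$ is the central character of an irreducible subquotient of $(\pi_w)_N\otimes\delta_P^{-1}$.
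\end{definition}

\begin{lemma}\label{lem.classical}
A $P$-ordinary pair is flagged by low subrepresentations. Conversely, suppose $\rho$ comes from $H^*_\lambda$ and $\pi_w$ is an irreducible principal series. If $(\rho,\chi)$ is flagged by low subrepresentations, then it is $P$-ordinary.
\end{lemma}
\begin{proof}
Write the subquotient as $(\sigma_1\otimes\cdots\otimes\sigma_r)\otimes\delta_P^{-1/2}$. Then $\WD(\rho|_{G_L})$ has the same semisimplification as $\bigoplus_i\rec(\sigma_i\otimes|\det|^{(1-n)/2})$. The $i$th summand has determinant $\psi_i|\cdot|^{-e_i}$. Hence its slopes sum to $h_{m_i}-h_{m_{i-1}}+v_p(\chi_i(p))$.

If $\chi$ is unitary, Lemma \ref{lem.low} gives a flag of low subrepresentations. The character $\det\gr_i$ has the same weights and Weil--Deligne representation as $\chi_i\epsilon^{-e_i}$, so the two are equal. For the converse, every ordering of the inducing characters occurs in the Jacquet module of $\pi_w$. Order them by slope and apply the same computation.
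\end{proof}

\section{Igusa varieties and their ordinary parts}\label{s.igusa}

In this section we construct $\Pi_b$, compute its smooth vectors, and prove Theorem \ref{main.flag}. We write $k=\Fpb$.

\subsection{Definitions}
By Morita equivalence and the polarization, the $p$-divisible group of the universal abelian variety is determined by a $p$-divisible group $\mathcal{X}$ of height $nf$ with $\cO_L$-action. In the isogeny class $b$, choose a completely slope divisible $\mathbb{X}=\bigoplus\mathbb{X}_i$ as in \S\ref{ss.intro-setup}. For $s$ sufficiently divisible, it has a model over $\F_{p^s}$ whose Frobenius endomorphism is an element
\[ z=(p^{z_1},\ldots,p^{z_r})\in Z,\qquad z_1>\cdots>z_r. \]

Let $\Ig$ be the scheme of isomorphisms $\mathbb{X}\cong\mathcal{X}$ over the special fiber at hyperspecial level. It is the quotient of the Caraiani--Scholze Igusa variety by the similitudes $\Z_p^\times$. We use the following facts from \cite[\S\S4.1--4.3]{CS17}; for affineness see \cite[\S8.1]{How}. The scheme $\Ig$ is perfect and affine, and $\Q_p^\times\times J$ acts on it. It is a torsor over a smooth affine central leaf, of dimension $d$, under $\underline{\mathrm{Aut}}(\mathbb{X})=\Gamma\ltimes U_0$. Here $\Gamma\leq J$ is compact open, and $U_0$ is generated by the groups $U_{ij}=\underline{\Hom}_{\cO_L}(\mathbb{X}_j,\mathbb{X}_i)$ for $i<j$.

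The quotient $Y=\Ig/U_0$ is Mantovan's Igusa variety \cite{Man}, again modulo similitudes. For $K\leq\Gamma$ open, $Y_K=Y/K$ is finite \'etale over the leaf and has perfection $\Ig/K$. Thus $J$ acts on the \'etale cohomology of the tower $(Y_K)_K$.

\subsection{The ordinary projector}
The next lemma is well known.

\begin{lemma}\label{lem.cartier}
Let $X/k$ be smooth and affine of pure dimension $d$. Then $H^i_c(X,\F_p)=0$ for $i\neq d$, and $H^d_c(X,\F_p)$ is finite. The space $H^0(X,\Omega^d)$ is the direct sum of a subspace $eH^0(X,\Omega^d)$ on which the Cartier operator is bijective and a subspace on which it is locally nilpotent. Moreover
\[ \Hom(H^d_c(X,\F_p),k)=eH^0(X,\Omega^d). \]
For finite \'etale maps, the trace on $H^d_c$ is dual to pullback of forms.
\end{lemma}
\begin{proof}
Let $j:X\to\overline{X}$ be a projective closure, and let $I$ be the invertible ideal of the hyperplane at infinity. Let $\varphi$ be Frobenius. The exact sequence
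\[ 0\to j_!\F_p\to I^{p^a}\xrightarrow{\varphi-1}I^{p^a}\to0 \]
identifies $H^i_c(X,\F_p)\otimes k$ with the summand of the finite dimensional space $H^i(\overline{X},I^{p^a})$ on which $\varphi$ is bijective, compatibly with $a$. By Grothendieck duality, the direct limit over $a$ of the duals of these spaces is $H^{d-i}(X,\Omega^d)$. The transpose of $\varphi$ becomes the Cartier operator. This group vanishes for $i\neq d$ because $X$ is affine. The last assertion is the compatibility of duality with finite traces.
\end{proof}

We define $\Pi_b$ as in \S\ref{ss.intro-setup}, with traces as transition maps and with the contragredient actions of $J$ and $\HH^S$. For a pro-$p$ group $K$, we call a representation \emph{cofree} if it is a finite direct sum of copies of $C(K,\Z_p)$.

\begin{proposition}\label{prop.cofree}
For $K\leq\Gamma$ open and pro-$p$, the representation $\Pi_b|_K$ is cofree and $\Pi_b^K=\Hom(H^d_c(Y_K,\Z_p),\Z_p)$. Moreover $\Pi_b\otimes k=eH^0(Y,\Omega^d)$.
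\end{proposition}
\begin{proof}
Let $K'\leq K$ be open and normal, and put $Q=K/K'$. A finite $\Z/p^a[Q]$-module $W$ defines a local system on $Y_K$ which is an iterated extension of copies of $\F_p$. By Lemma \ref{lem.cartier}, the functor $W\mapsto H^d_c(Y_K,W)$ is exact. It is therefore the tensor product with $H^d_c(Y_{K'},\Z/p^a)$, and this module is flat, hence free, over $\Z/p^a[Q]$. Its $Q$-coinvariants are $H^d_c(Y_K,\Z/p^a)$. Passing to the limit and dualizing gives the first sentence. The second follows from Lemma \ref{lem.cartier}.
\end{proof}

The following lemma and remark relate $\Pi_b$ to the function spaces of \cite{How}. They are not used in the proofs of the main theorems.

\begin{lemma}\label{lem.volume}
The sheaf $\Omega^d_Y$ has a nowhere vanishing section which is invariant under prime-to-$p$ Hecke correspondences and is an eigenvector for $\Gamma$. The Cartier operator thus defines an operator on $\cO(Y)=\cO(\Ig)^{U_0}$ whose ordinary part is $\Pi_b\otimes k$, twisted by a character of $\Gamma$.
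\end{lemma}
\begin{proof}
Over $\Ig$, Kodaira--Spencer trivializes the tangent bundle of the Shimura variety, with fiber the tangent space of the deformation space of $\mathbb{X}$. By Serre--Tate theory, the tangent bundle of the leaf has the same fiber in this trivialization at every $k$-point. Since $\Ig$ is reduced with dense $k$-points, this subbundle is constant. Its determinant therefore descends by means of a character of $\underline{\mathrm{Aut}}(\mathbb{X})$.

The element of $\Gamma$ acting by $-1$ on $\mathbb{X}_i$ alone inverts $U_{ij}$, and $2$ is invertible on $U_{ij}$. So the character is trivial on $U_0$, and the trivialization descends to $Y$. It depends only on the $p$-divisible group, so it is Hecke invariant.
\end{proof}

\begin{remark}\label{rem.coinvariants}
Suppose two slopes of $\mathbb{X}$ differ by less than $1$. Then some $U=U_{ij}$ is the Tate module of a $p$-divisible group $H$ of slope strictly between $0$ and $1$, so the distribution algebra of $H[p]=p^aU/p^{a+1}U$ is local. Since $\Ig$ is a torsor over an affine scheme, $\cO(\Ig)$ is an injective representation of the profinite group scheme $p^aU$. Hence $\cO(\Ig)^{p^{a+1}U}$ is free over this local algebra, and its socle $\cO(\Ig)^{p^aU}$ dies in the coinvariants. Every function is fixed by some $p^aU$. So the coinvariants of \cite[\S8.2]{How} vanish mod $p$, and therefore vanish.
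\end{remark}

\subsection{Smooth vectors}
Let $\LJ$ be Badulescu's map \cite{Bad07} from virtual representations of $M$ to those of $J$. Up to sign, it sends a standard module to the corresponding standard module if its Levi subgroup transfers to $J$, and to zero otherwise. It commutes with twists and contragredients, and it preserves central characters. Put $[H_{c,\ell}]=\sum_i(-1)^i[\varinjlim H^i_c(Y_K,\overline{\Q}_\ell)]$.

\begin{theorem}[Shin, {\cite[Theorem 6.7]{Shi}}]\label{thm.shin}
There is a constant $c\neq0$ such that, after passing to the limit over tame levels,
\[ [H_{c,\ell}]=c\cdot\LJ\big([H_0]_{\overline{N}}\otimes\delta_P\big) \]
as virtual admissible representations of $G(\A_f^p)\times J$.
\end{theorem}

As a check on the ordering of the blocks, note that Frobenius acts on $\Ig$ as $(p^s,z)^{-1}$, and on top degree cohomology by $p^{sd}=\delta_P(z^{-1})$.

Write $\Pi_b^\sm=\bigcup_K\Pi_b^K\otimes\Qpb$.

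\begin{proposition}\label{prop.smooth}
As virtual $\HH^S\times J$-modules, $[\Pi_b^\sm]=(-1)^dc\cdot\LJ(\Ord[H_0])$.
\end{proposition}
\begin{proof}
Define $[H_{c,\mathrm{rig}}]$ in the same way using rigid cohomology. We first claim that $[H_{c,\mathrm{rig}}]$ and $[H_{c,\ell}]$ have the same character. An element of $G(\A_f^p)\times J$ acts on the perfection of the tower. Frobenius is invertible on motives with rational coefficients, so each double coset defines an endomorphism of the motive of $Y_K$ in $DM_{\mathrm{gm}}(k,\Q)$. This category is rigid, and $\ell$-adic and rigid cohomology are tensor functors on it \cite{CD}. The alternating trace of the double coset is therefore the same rational number in both theories. Poincar\'e duality gives the claim for compact supports.

Next, $H^i_c(Y_K,\Q_p)$ spans the slope zero part of $H^i_{c,\mathrm{rig}}(Y_K)$, functorially in $Y_K$ \cite{ELS,BBE}. The relative Frobenius isogeny shows that the $p^s$-Frobenius of $\Ig$ is the action of $(p^s,z)^{-1}\in\Q_p^\times\times J$. The element $(p,1)$ has finite order on $\Ig/K$. Indeed, let $\alpha\in E^\times$ generate a power of the prime over $p$ that is not below $w$. Then $\alpha$ acts trivially, its similitude is a positive power of $p$, and a power of its remaining components lies in $K^p\times K$. So the slope zero part is the part where $z$ has unit eigenvalues.

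By Lemma \ref{lem.cartier}, the part of $[H_{c,\ell}]$ where $z$ has unit eigenvalues is therefore $(-1)^d[\varinjlim H^d_c(Y_K,\Qpb)]$. Since $Z$ preserves $H^d_c(Y_K,\Z_p)$, this is also the part where all of $Z$ acts by unitary characters. Its contragredient is $(-1)^d[\Pi_b^\sm]$ by Proposition \ref{prop.cofree}. Now apply Theorem \ref{thm.shin}, using that $[H_0]$ is self-dual and that $(\pi_{\overline{N}}\otimes\delta_P)^\vee=(\pi^\vee)_N\otimes\delta_P^{-1}$.
\end{proof}

\subsection{Galois representations}
By definition, $\T_b$ is the inverse limit of the images of $\HH$ in $\mathrm{End}(\Pi_b^K/p^a)$. It is a finite product of profinite local rings. Let $\Sigma_b$ be the set of eigensystems of $\HH$ in $\Pi_b^\sm$. By Proposition \ref{prop.smooth}, these are $P$-ordinary of weight $0$.

\begin{proposition}\label{prop.dense}
There is an integer $C$ such that every $t\in\T_b$ vanishing on $\Sigma_b$ satisfies $t^C=0$.
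\end{proposition}
\begin{proof}
We claim that the generalized $\HH^S$-eigenspaces of $\Pi_b^\sm$ have bounded length as representations of $J$. Shrinking $K^p$ only enlarges them, so we may assume that Lemma \ref{lem.mult} applies. The class of the generalized $\theta$-eigenspace is $\pm c\,m_\theta\,\LJ(\Ord(\pi_w))$, and $\Ord(\pi_w)$ has length at most $n!$. For a given cuspidal support, the decomposition matrix of the standard modules of $M$ is unitriangular, with size and entries at most $n!$. Standard modules of $J$ have length at most $n!$. So the sum of the absolute values of the coefficients of $\LJ(\sigma)$, for $\sigma$ irreducible, is bounded in terms of $n$. This proves the claim.

Let $C$ be a bound for the lengths. Each generalized eigenspace has a filtration with at most $C$ steps such that $\T_b$ acts on each graded piece through an element of $\Sigma_b$. Hence $t^C$ kills $\Pi_b^\sm$. Since $\T_b$ acts faithfully on $\Pi_b^\sm$, we get $t^C=0$.
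\end{proof}

\begin{proof}[Proof of Theorem \ref{main.flag}]
By Proposition \ref{prop.dense} and compactness, $A=\T_b^\red$ is the closure of the image of $\HH$ in $\prod_{\Sigma_b}\overline{\Z}_p$. By Chebotarev and \cite[Example 2.32]{Che14}, the representations associated to the elements of $\Sigma_b$ glue to a continuous determinant of $G_{F,S}$ over $A$. Each local factor of $A$ is topologically generated by a pseudodeformation ring and the image of $Z$. So $A$ is noetherian. Every point of $A$ has an associated semisimple representation.

Consider the affine $A$-scheme of finite type classifying representations of the Cayley--Hamilton quotient of $A[[G_{F,S}]]$ on a based module of rank $n$ that induce this determinant. By \cite[Theorems 2.20 and 3.8]{WE}, its closed $\GL_n$-stable subsets have closed image in $\Spec A$. In each geometric fiber, every orbit closure contains the semisimple representation.

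The locus of representations that are flagged for the tautological character $Z\to A^\times$ is $\GL_n$-stable. It is closed because the flag variety is proper. Its image contains $\Sigma_b$ by Lemma \ref{lem.classical}, so it is all of $\Spec A$. The locus therefore contains the semisimple representation over every point.
\end{proof}

\section{Comparison with completed cohomology}\label{s.ord}

In this section we prove Theorem \ref{main.JL}. We assume that $\rb$ is decomposed generic, and we let $\fm\subset\HH^S$ be the corresponding maximal ideal.

\subsection{Ordinary parts}
By \cite[Theorem 1.1]{CS17}, $H^i(\Sh_K(\mathbb{C}),\F_p)_\fm$ vanishes outside the middle degree. Let $\widetilde{H}$ be the completed cohomology in the middle degree with coefficients in $\Z_p$, localized at $\fm$. We write $H_{\lambda,\fm}$ for the localization of $H^*_\lambda$, which lies in the same degree. By Hochschild--Serre, $\widetilde{H}$ is cofree over every pro-$p$ open subgroup of $\GL_n(L)$, and its locally $V_\lambda$-algebraic vectors are $H_{\lambda,\fm}\otimes V_\lambda$ \cite[\S2.2]{Em06b}.

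Put $N_0=N(\cO_L)$ and $Z^+=\{t\in Z: tN_0t^{-1}\subseteq N_0\}$. For $t\in Z^+$, the operator $h_t=\sum_{u\in N_0/tN_0t^{-1}}ut$ acts on $\widetilde{H}^{N_0}$. Emerton's ordinary part \cite{Em10} is
\[ \Pi_P=e\widetilde{H}^{N_0},\qquad e=\lim_j h_z^{j!}. \]
It is a representation of $M$ on which $t\in Z^+$ acts by $h_t$. Let $\T_{P,\fm}$ be the completion of $\HH$ acting on $\Pi_P$. For $a\geq1$, let $M_a$ be the kernel of $M(\cO_L)\to M(\cO_L/p^a)$.

\begin{lemma}\label{lem.ord}
The representation $\Pi_P$ is cofree over $M_1$, and $\Pi_P^\sm=\Ord(H_{0,\fm})$. Every $P$-ordinary pair of any weight that has this tame level and lies over $\fm$ is a point of $\T_{P,\fm}$.
\end{lemma}
\begin{proof}
This is standard; compare \cite[\S4]{BD}. For $c\geq a$, let $I(a,c)\leq\GL_n(\cO_L)$ consist of the matrices that lie in $P$ mod $p^c$ and in $N$ mod $p^a$. The operator $h_z$ maps $I(a,c+1)$-invariants to $I(a,c)$-invariants. Hence
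\[ (\Pi_P/p^j)^{M_a}=e(\widetilde{H}/p^j)^{I(a,a)}. \]
This is a direct summand of a finite free $\Z/p^j[M_1/M_a]$-module, since $I(1,a)/I(a,a)=M_1/M_a$. So $\Pi_P$ is cofree.

Casselman's canonical lift identifies the finite slope part of $\pi_w^{N_0}$ with $(\pi_w)_N\otimes\delta_P^{-1}$. In weight $0$, all the $h_t$ have integral eigenvalues, and each divides a power of $h_z$. So $h_z$ has a unit eigenvalue exactly when the character of $Z$ is unitary. This describes $\Pi_P^\sm$. For the last assertion, take the canonical lift of a $\psi$-eigenvector and tensor it with a highest weight vector of $V_\lambda$.
\end{proof}

\subsection{Two dense sets of points}
Let $\Sigma_P$ be the set of eigensystems of $\HH$ in $\Pi_P^\sm$. Let $\Sigma_{\mathrm{sc}}\subseteq\Sigma_P$ consist of those coming from a supercuspidal subquotient. Let $\Sigma_{\mathrm{ps}}\subseteq\Sigma_P$ consist of those coming from an irreducible subquotient with cuspidal support on $T$.

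\begin{proposition}\label{prop.types}
If $t\in\T_{P,\fm}$ vanishes on $\Sigma_{\mathrm{sc}}$, then $t^{n!}=0$. If $p>n$, the same holds for $\Sigma_{\mathrm{ps}}$.
\end{proposition}
\begin{proof}
We follow \cite[\S7]{Sch}. Choose a block diagonal matrix $X$ over $\cO_L$ with non-zero reduction $\overline{X}$. In the first case, we require each block of $\overline{X}$ to have irreducible characteristic polynomial. In the second, we require $\overline{X}$ to be diagonal with distinct entries. Consider the surjective homomorphism
\[ \kappa_a:M_a\to\Z/p^a,\qquad 1+p^ax\mapsto\mathrm{Tr}_{L/\Q_p}\mathrm{tr}(Xx). \]
Let $\psi$ be a character of $\Z/p^a$ of order $p^j>1$. The restriction of $\psi\circ\kappa_a$ to $M_{a+j-1}$ is the character of $M_{a+j-1}/M_{a+j}$ defined by a non-zero multiple of $\overline{X}$.

Suppose an irreducible representation $\sigma$ of $M$ contains $\psi\circ\kappa_a$. Embed $\sigma$ in the induction of a supercuspidal $\sigma'$ from a standard parabolic $Q\leq M$. By the Iwasawa decomposition, a conjugate of $\overline{X}$ lies in the Lie algebra of $Q$, and $\sigma'$ contains the character defined by a multiple of its Levi component. In the first case this forces $Q=M$. In the second it forces $Q$ to be a Borel subgroup, because a supercuspidal representation contains no split fundamental stratum \cite[\S8.2]{BK}.

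Now $\Pi_P^\sm$ is a direct sum of representations $\Ord(\pi_w)$ of length at most $n!$, on each of which $\HH^S$ acts by scalars. It follows that $t'=t^{n!}$ kills the $\psi\circ\kappa_a$-eigenspace for every $\psi\neq1$. Put $W=\Pi_P^{\ker\kappa_a}$. Then $t'W\subseteq\Pi_P^{M_a}$. Since $W$ is free over $\Z_p[\Z/p^a]$, the norm map $W\to\Pi_P^{M_a}$ is surjective. Hence $t'\,\Pi_P^{M_a}\subseteq p^a\Pi_P$. Letting $a\to\infty$ gives $t'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.JL}]
Let $\Sigma_{b,\fm}$ be the part of $\Sigma_b$ over $\fm$. By Proposition \ref{prop.smooth} and Lemma \ref{lem.ord}, $[\Pi_{b,\fm}^\sm]$ is a non-zero multiple of $\LJ[\Pi_P^\sm]$. Thus $\Sigma_{b,\fm}\subseteq\Sigma_P$.

If $\sigma$ is a supercuspidal representation of $M$, its Jacquet--Langlands transfer is supercuspidal. This transfer occurs in $\LJ$ of no other standard module, and $\sigma$ occurs in the expansion of no other irreducible representation. So no cancellation is possible, and $\Sigma_{\mathrm{sc}}\subseteq\Sigma_{b,\fm}$.

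By Proposition \ref{prop.dense}, $\T_{b,\fm}^\red$ is the closure of $\HH$ in $\prod_{\Sigma_{b,\fm}}\overline{\Z}_p$. By Proposition \ref{prop.types}, $\T_{P,\fm}^\red$ is the closure of $\HH$ in $\prod_\Sigma\overline{\Z}_p$ for any $\Sigma$ with $\Sigma_{\mathrm{sc}}\subseteq\Sigma\subseteq\Sigma_P$.
\end{proof}

\section{The infinite fern in a Levi subgroup}\label{s.fern}

In this section we prove Theorem \ref{main.fern}. We assume that $p>n$ and that $\rb$ is irreducible and decomposed generic.

\subsection{Flagged deformations}
Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and fix a mod $p$ character $\cb$ of $Z$. Let $R$ be the universal ring for deformations $\rho$ of $\rb$ to $G_{F,S}$ with $\rho^c\cong\rho^\vee\otimes\epsilon^{1-n}$. Let $\Lambda$ be the deformation ring of $\cb$, and put $A=R\widehat{\otimes}_\cO\Lambda$.

Let $\cF$ be the projective $A[1/p]$-scheme of filtrations that make the universal pair flagged, and let $\mathfrak{X}\subseteq\Spec A[1/p]$ be its image. This is the space of flagged polarized deformations. The local factor of $(\T_b\otimes\cO)^\red$ at $(\rb,\cb)$ is a quotient of $A$, possibly zero. We write $\cE$ for its generic fiber. By Theorem \ref{main.flag}, $\cE\subseteq\mathfrak{X}$. By Theorem \ref{main.JL} we may also compute $\cE$ using $\Pi_P$. In particular, $\cE$ contains every $P$-ordinary pair of this tame level that lifts $(\rb,\cb)$.

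\begin{theorem}\label{thm.fern}
The scheme $\cE$ is a union of irreducible components of $\mathfrak{X}$, each of dimension $d_P$. If $x=(\rho,\chi)\in\cE$ is $P$-ordinary and $\rho|_{G_{F(\zeta_{p^\infty})}}$ is irreducible, then exactly one irreducible component of $\mathfrak{X}$ passes through $x$.
\end{theorem}

\subsection{The upper bound}
Let $\rho$ be a lift of $\rb$ coming from $H^*_\lambda$, and let $T_\rho=H^1(G_{F^+,S},\ad\rho)$ be the tangent space of $R[1/p]$ at $\rho$. Let $D_\tau$ be the $\tau$-part of $D_{\mathrm{dR}}(\rho|_{G_L})$. Its Hodge filtration is a complete flag.

Fontaine's nilpotent operator on $D_{\mathrm{pdR}}$ of a first order deformation \cite[\S3]{BHS19} defines a linear map
\[ \nu=(\nu_\tau):T_\rho\to\bigoplus_\tau\Fil^0\mathrm{End}(D_\tau). \]
Its kernel consists of the de Rham deformations. If a subrepresentation of $\rho|_{G_L}$ deforms along a tangent vector, then each $\nu_\tau$ preserves the corresponding subspace of $D_\tau$.

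\begin{lemma}\label{lem.upper}
Let $x=(\rho,\chi)\in\cE$ be $P$-ordinary with $\rho|_{G_{F(\zeta_{p^\infty})}}$ irreducible. Then $\nu$ is injective. There is a unique point $\tilde{x}\in\cF$ over $x$, and $\dim T_{\tilde{x}}\cF\leq d_P$.
\end{lemma}
\begin{proof}
All local components of $\pi$ are generic, so the kernel of $\nu$ is the Bloch--Kato Selmer group $H^1_f(F^+,\ad\rho)$ \cite[\S1]{All16}. Thorne \cite{Tho} proves that this group vanishes whenever $\rho|_{G_{F(\zeta_{p^\infty})}}$ is irreducible.

By Lemma \ref{lem.classical}, $x$ is flagged by low subrepresentations. Any flag with the same determinants has the same sums of weights. So it also consists of low subrepresentations, and is the same flag. Comparing weights gives $\Hom_{G_L}(\Fil_i,\rho/\Fil_i)=0$. Hence $T_{\tilde{x}}\cF$ injects into $T_\rho$.

The subspace of $D_\tau$ defined by $\Fil_i$ is complementary to the step of codimension $m_i$ in the Hodge flag. The two filtrations therefore split $D_\tau$ into summands of dimensions $n_1,\ldots,n_r$. For a vector in $T_{\tilde{x}}\cF$, the operator $\nu_\tau$ preserves each summand and a complete flag in it. This leaves at most $\sum_i n_i(n_i+1)/2$ dimensions for each $\tau$.
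\end{proof}

\subsection{Linear algebra}
Let $D$ be a vector space with a basis $x_1,\ldots,x_n$ and a complete flag $D=H_1\supset\cdots\supset H_{n+1}=0$. Put $\cR_a=\langle x_1,\ldots,x_a\rangle$, and suppose that $\cR_a\oplus H_{a+1}=D$ for all $a$.

For an increasing complete flag $\cR'$, let $\fa(\cR')$ be the space of endomorphisms that preserve $\cR'$ and $H$ and act by the same scalar on $\cR'_a/\cR'_{a-1}$ and on $H_a/H_{a+1}$, for every $a$. For $i\leq j$, let $\cR^{ij}$ be the flag obtained by moving $x_j$ to the $i$th place in the ordered basis. The following is a variant of \cite[\S2]{HMS} and \cite[\S\S2--3]{HS}.

\begin{lemma}\label{lem.linalg}
Each $\fa(\cR^{ij})$ has dimension $n$. There are elements $\nu_{ij}\in\fa(\cR^{ij})$, for $i\leq j$, that are linearly independent.
\end{lemma}
\begin{proof}
Let $u\in S_n$ be the relative position of $\cR'$ and $H$, so that $H$ induces a jump at $u(a)$ on $\cR'_a/\cR'_{a-1}$. In a basis adapted to both flags, the off-diagonal entries of an element of $\fa(\cR')$ are indexed by the inversions of $u$. Its diagonal entries are constant on the cycles of $u$. So $\dim\fa(\cR')$ is the length of $u$ plus its number of cycles.

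For $\cR$ we have $u=1$. We reach $\cR^{ij}$ by changing the steps $j-1,j-2,\ldots,i$ one at a time. Changing step $a$ either preserves $u$ or multiplies it by $(a,a+1)$. Hence $u$ is a product of $l$ distinct simple transpositions for some $l$. It has length $l$ and $n-l$ cycles, which gives the dimension.

Let $\phi_i$ be a linear form with kernel $\cR_{i-1}+H_{i+1}$. Let $v_{ij}$ be the projection of $x_j$ to $H_i$ along $\cR_{i-1}$, and put $\nu_{ij}=v_{ij}\otimes\phi_i$. This operator kills $\cR^{ij}_{i-1}$ and $H_{i+1}$, and its image lies in $\cR^{ij}_i\cap H_i$. So it preserves both flags. For either flag, it acts by its trace on the $i$th graded piece and by zero on the others. Finally, the $\phi_i$ are independent, and so are the $v_{ij}$ for fixed $i$.
\end{proof}

\subsection{The eigenvariety}
\subsubsection{}\label{sss.eigen}
Let $\cY$ be the reduced eigenvariety attached to Emerton's Jacquet module of $\widetilde{H}$ for $B$. Its points are the pairs $(\rho,\delta)$, with $\delta$ a character of $T$, that occur as eigensystems on the locally analytic $N_B(\cO_L)$-invariant vectors of $\widetilde{H}[1/p]$. Here dominant elements of $T$ act by the analogs of the operators $h_t$.

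Call $(\rho,\delta)$ \emph{classical} if $\rho$ comes from $H_{\lambda,\fm}$ and $\delta=\psi\lambda$, where $\psi$ occurs in $(\pi_w)_{N_B}\otimes\delta_B^{-1}$. Every such pair is a point of $\cY$. Since $\widetilde{H}$ is cofree, $\cY$ has the following properties \cite[Proposition 4.2.36, Theorem 4.4.5]{Em06a}; see also \cite[\S3]{BHS17}.
\begin{enumerate}
\item It is equidimensional of dimension $nf$. Each point has a basis of affinoid neighborhoods $\Omega$ such that every irreducible component of $\Omega$ is finite and surjective over a connected affinoid neighborhood of its weight $\delta|_{T(\cO_L)}$.
\item Suppose $\delta=\psi\lambda$ with $\psi$ smooth. If all the gaps $\lambda_{\tau,j}-\lambda_{\tau,j+1}$ are large compared with the valuations of the $\delta_j(p)$, then the point is classical.
\end{enumerate}

\subsubsection{}
At a classical point, the Weil--Deligne representation has the ordered constituents $\psi_j|\cdot|^{1-j}$. Their slopes are $s'_j=v_p(\delta_j(p))+\sum_\tau k_{\tau,j}$. When these characters are distinct, they define lines in each $D_\tau$, and their ordering defines a flag $\cR$.

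Call the point \emph{good} if $s'_{j+1}-s'_j>f$ for all $j$ and $\cR$ is opposite to the Hodge flag for all $\tau$. At a good point the monodromy operator vanishes, $\pi_w$ is an irreducible principal series, and $\rho|_{G_L}$ is trianguline with parameter $(\delta_j\epsilon^{1-j})_j$.

\begin{lemma}\label{lem.good}
Good points are Zariski dense in each neighborhood $\Omega$, as in \S\ref{sss.eigen}, of a classical point. At a good point, $\rho|_{G_{F(\zeta_{p^\infty})}}$ is irreducible.
\end{lemma}
\begin{proof}
The valuations of the $\delta_j(p)$ are bounded on $\Omega$. The points of locally algebraic weight with all gaps larger than a given constant are Zariski dense. For a large constant they are classical and satisfy $s'_{j+1}-s'_j>f$. By weak admissibility, the sum of the Hodge weights of $\cR_a$ is at most $s'_1+\cdots+s'_a$, which exceeds $h_a$ by a bounded amount. When the gaps are large, this forces $\cR_a$ to have the lowest weights for every $\tau$. So these points are good.

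If $\rho|_{G_{F(\zeta_{p^\infty})}}$ is reducible, then $\rho\cong\rho\otimes\eta$ for a non-trivial finite order character $\eta$ of $\mathrm{Gal}(F(\zeta_{p^\infty})/F)$. Twisting by $\eta$ preserves slopes. The slopes are distinct at a good point, so $\eta|_{G_L}=1$. This is impossible, since $w$ is totally ramified in $F(\zeta_{p^\infty})$.
\end{proof}

\subsubsection{}\label{sss.BHS}
Let $y=(\rho,\delta')$ be obtained from a good point by reordering the constituents, and let $\cR'$ be its flag. It is a classical point. By Lemma \ref{lem.good}, a neighborhood of $y$ maps to the trianguline variety. No ratio of two distinct constituents is $1$ or $|\cdot|$, so the local model of Breuil--Hellmann--Schraen applies at $y$ \cite[Propositions 3.7.2, 3.7.3, Corollary 3.7.8]{BHS19}.

We use the following consequences for a tangent vector to the trianguline variety. It is determined by the underlying deformation of $\rho|_{G_L}$. The operator $\nu_\tau$ preserves $\cR'$. Its eigenvalue on $\cR'_a/\cR'_{a-1}$ equals its eigenvalue on the Hodge graded piece whose weight is that of the $a$th parameter, which here is $k_{\tau,a}$. Thus $T_y\cY$ injects into $T_\rho$, and $\nu$ maps it into $\bigoplus_\tau\fa_\tau(\cR')$, where $\fa_\tau$ is formed in $D_\tau$.

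\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{thm.fern}]
Let $\cY^{\mathrm{ord}}\subseteq\cY$ be the open subspace where $\delta|_Z$ is unitary and lifts $\cb$. For $t\in Z^+$, the operators $h_t$ formed with $N_0$ and with $N_B(\cO_L)$ agree. So an eigenvector for a point of $\cY^{\mathrm{ord}}$ lies in $\Pi_P\otimes\Qpb$. Since $\cY$ is reduced, $(\rho,\delta)\mapsto(\rho,\delta|_Z)$ defines a morphism $\cY^{\mathrm{ord}}\to\cE$.

Every point of $\Sigma_{\mathrm{ps}}\cap\cE$ lifts to a classical point of $\cY^{\mathrm{ord}}$, by transitivity of Jacquet modules. By Proposition \ref{prop.types} and Lemma \ref{lem.good}, the images of good points are therefore Zariski dense in $\cE$. These images are $P$-ordinary.

Let $\mathcal{C}$ be an irreducible component of $\cE$. Since $\cE$ is reduced and excellent, there is a good point $y\in\cY^{\mathrm{ord}}$ whose image $x$ lies on $\mathcal{C}$ and is a regular point of $\cE$. For $i\leq j$ \emph{in the same block of $M$}, let $y_{ij}$ be the reordering of $y$ with flag $\cR^{ij}$. This reordering does not change $\delta|_Z$. So $y_{ij}$ lies in $\cY^{\mathrm{ord}}$ and maps to $x$.

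By \S\ref{sss.BHS} and Lemmas \ref{lem.upper} and \ref{lem.good}, the composite
\[ T_{y_{ij}}\cY\to T_x\cE\to T_\rho\xrightarrow{\nu}\bigoplus_\tau\mathrm{End}(D_\tau) \]
is injective, with image contained in $\bigoplus_\tau\fa_\tau(\cR^{ij})$. The source has dimension at least $nf$, and this last space has dimension $nf$ by Lemma \ref{lem.linalg}. So the image is the whole space. Thus $\nu(T_x\cE)$ contains the elements $\nu_{ij}$ in each $\tau$-component separately. There are $d_P$ of these and they are independent. Hence $\dim\mathcal{C}=\dim T_x\cE\geq d_P$.

On the other hand, $\cF\to\mathfrak{X}$ is proper and surjective with a single point over $x$. So $\dim_x\mathfrak{X}\leq d_P$ by Lemma \ref{lem.upper}. It follows that $\mathcal{C}$ is a component of $\mathfrak{X}$ of dimension $d_P$.

Finally, let $x$ be any point as in the second assertion. By the first assertion, $\cF$ has dimension at least $d_P$ at $\tilde{x}$. So it is regular there, by Lemma \ref{lem.upper}. Each component of $\mathfrak{X}$ through $x$ is the image of a component of $\cF$ through $\tilde{x}$, and there is only one of these.
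\end{proof}

\section{Local-global compatibility: the converse}\label{s.converse}

In this section we prove Theorem \ref{main.converse}, and we keep its hypotheses. In both parts the condition is necessary by Theorem \ref{main.flag}, so it remains to prove sufficiency.

\subsection{Lifting theorems}
\subsubsection{}\label{sss.BLGGT}
Let $\Sigma$ be a finite set of places of $F^+$, all split in $F$, containing $p$ and the places where $\cD$ or $\rho_0$ ramifies. Choose a place of $F$ over each, taking $w$ over $p$. For $v\in\Sigma\setminus\{p\}$, choose a geometrically irreducible component $R_v$ of the reduced $\cO$-flat lifting ring of $\rb|_{G_{F_v}}$. It has dimension $1+n^2$. At $w$, choose a potentially diagonalizable component of a crystalline lifting ring of regular weight. Under hypotheses (i) and (ii), the following hold \cite[Theorems 4.4.1, 2.3.2, 4.2.1]{BLGGT}.
\begin{enumerate}
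\item The polarized deformation ring of $\rb$ with these local conditions, unramified outside $\Sigma$, has a point of characteristic zero.
\item This ring is finite over $\cO$.
\item Each of its points of characteristic zero comes from a regular algebraic conjugate self-dual cuspidal representation $\pi$.
\end{enumerate}

We always choose $R_v$ to contain the parameter of an essentially square-integrable representation when $\cD$ is non-split at $v$. That parameter and the parameter of $\pi_v$ are both generic. They therefore have the same restriction to inertia, including monodromy \cite[Lemmas 1.3.2, 1.3.4]{BLGGT}. Hence $\pi_v$ is essentially square-integrable, and $\pi$ occurs in some $H^*_\lambda$ by Theorem \ref{thm.BC}. Moreover $\pi_w$ is unramified and generic, so it is an irreducible principal series.

\subsubsection{}\label{sss.separated}
Consider an extension of crystalline representations in which every weight of the quotient exceeds every weight of the subrepresentation by at least $2$. Such an extension is crystalline \cite[Lemma 6.3.1]{EG}. It is potentially diagonalizable if both pieces are \cite[\S1.4]{BLGGT}. We call such weights \emph{separated}. Weights can be separated, without changing reductions, by twisting by powers of $\epsilon^{p-1}$.

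\begin{lemma}\label{lem.lift}
Let $\overline{V}$ be a mod $p$ representation of $G_L$ with a stable filtration. Then $\overline{V}$ has a potentially diagonalizable crystalline lift of regular weight with the following property. For each step $\overline{W}$ of the filtration, the lift has a low subrepresentation of dimension $\dim\overline{W}$ whose determinant lifts $\det\overline{W}$.
\end{lemma}
\begin{proof}
Refine the filtration to a composition series and argue by induction on its length. An irreducible representation has a regular crystalline lift induced from a character of an unramified extension, and this lift is potentially diagonalizable.

In general, let $\overline{V}_1$ be the largest proper step. Let $V_1$ be a lift of $\overline{V}_1$ given by induction. Let $V_2$ be an induced lift of $\overline{V}/\overline{V}_1$, with weights separated from those of $V_1$. By \cite[Theorem 6.3.2]{EG}, $\overline{V}$ lifts to an extension of $V_2$ by some $V_1'$ lying on the same component of the crystalline lifting ring as $V_1$. By Lemma \ref{lem.low}(2), $V_1'$ still has the required low subrepresentations. These, and $V_1'$ itself, are low in the extension. We conclude by \S\ref{sss.separated}.
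\end{proof}

\subsection{Mod $p$ eigensystems}
\begin{proof}[Proof of Theorem \ref{main.converse}(1)]
Suppose $(\rb,\cb)$ is flagged. Apply \S\ref{sss.BLGGT}, using components through $\rho_0$ away from $p$ and a component through the lift of Lemma \ref{lem.lift} at $w$. We obtain a lift $\rho$ coming from some $H^*_\lambda$. By Lemma \ref{lem.low}(2), there is a lift $\chi$ of $\cb$ such that $(\rho,\chi)$ is flagged by low subrepresentations. This pair is $P$-ordinary by Lemma \ref{lem.classical}. By Lemma \ref{lem.ord} and Theorem \ref{main.JL}, it is a point of $\T_b$.

Hence $(\rb,\cb)$ is a point of $\T_b$. It factors through the algebra acting faithfully on some finite module $\Pi_b^K/p^a$, so it has an eigenvector in $\Pi_b\otimes\Fpb$.
\end{proof}

\subsection{$p$-adic eigensystems}
\begin{proof}[Proof of Theorem \ref{main.converse}(2)]
Suppose $x=(\rho,\chi)$ is flagged, and enlarge $\cO$ so that everything is defined over it. Reducing the flag gives a flag of $\rb|_{G_L}$, with graded pieces $\overline{V}_1,\ldots,\overline{V}_r$. We will find a $P$-ordinary pair on a component of $\mathfrak{X}$ through $x$.

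\emph{The local ring at $w$.} Let $R_w^{\mathrm{fl}}$ classify lifts of $\rb|_{G_L}$ together with a stable lift of its flag. Since $\rb|_{G_L}$ is generic, there are no non-zero maps from a step of the flag to the quotient by that step. So $R_w^{\mathrm{fl}}$ is a quotient of the lifting ring.

By genericity and local duality, $H^2(G_L,-)$ vanishes on every subquotient of $\ad\rb$. Hence the lifting ring $R_i$ of $\overline{V}_i$ is formally smooth over $\cO$ of relative dimension $(1+f)n_i^2$. Likewise $R_w^{\mathrm{fl}}$ is formally smooth of relative dimension $n^2+f\dim_LP$. After choosing a basis adapted to the universal flag, it is also formally smooth over $\widehat{\bigotimes}_iR_i$.

By Lemma \ref{lem.lift}, we can choose for each $i$ a potentially diagonalizable crystalline component in $\Spec R_i$ of regular weight, with the weights separated as $i$ increases. It has relative dimension $n_i^2+fn_i(n_i-1)/2$ \cite[Theorem 3.3.8]{Kis}. Let $\mathcal{W}\subseteq\Spec R_w^{\mathrm{fl}}$ be the preimage of the product of these components. Then $\mathcal{W}$ is geometrically irreducible and $\cO$-flat, of codimension $d_P$. By \S\ref{sss.separated}, it lies in a potentially diagonalizable component of a crystalline lifting ring. At each of its points of characteristic zero, the flag consists of low subrepresentations.

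\emph{A component through $x$.} Take $\Sigma$ as in \S\ref{sss.BLGGT}, containing the places where $\rho$ ramifies. Take each $R_v$ to pass through $\rho$; this is compatible with our convention because $\rho$ has discrete type. Consider the ring of polarized deformations of $\rb$ that are framed at $\Sigma$ and unramified outside $\Sigma$. By \cite[Corollary 2.2.12, Lemma 2.3.4]{CHT}, it has a presentation over the completed tensor product of the local lifting rings with at most $fn(n-1)/2$ more relations than generators. Here we use that $\rb$ is odd and that $H^0(G_{F^+},\ad\rb(1))=0$, by (i).

Base change this presentation to $R_w^{\mathrm{fl}}\widehat{\otimes}\widehat{\bigotimes}_vR_v$, and let $\mathcal{C}$ be an irreducible component through the point defined by $\rho$ and its flag. Then $\mathcal{C}$ is $\cO$-flat, and
\[ \dim\mathcal{C}\geq1+n^2|\Sigma|+f\dim_LP-f\,\frac{n(n-1)}{2}=1+n^2|\Sigma|+d_P. \]

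\emph{A classical point on this component.} Let $\mathcal{C}'$ be the preimage of $\mathcal{W}$ in $\mathcal{C}$. The completed product of $\mathcal{C}$ and $\mathcal{W}$ over $\cO$ has dimension $\dim\mathcal{C}+\dim\mathcal{W}-1$. Since $R_w^{\mathrm{fl}}$ is a power series ring over $\cO$, the scheme $\mathcal{C}'$ is cut out of this product by $\dim R_w^{\mathrm{fl}}-1$ equations. Therefore
\[ \dim\mathcal{C}'\geq\dim\mathcal{C}-d_P\geq1+n^2|\Sigma|. \]
On the other hand, $\mathcal{C}'$ is closed in the framed version of a deformation space from \S\ref{sss.BLGGT}. The ring of that space is a power series ring in $n^2|\Sigma|$ variables over a finite $\cO$-algebra. So the special fiber of $\mathcal{C}'$ has dimension at most $n^2|\Sigma|$, and $\mathcal{C}'$ has a point of characteristic zero.

Let $x'=(\rho',\chi')$ be the resulting flagged pair. By \S\ref{sss.BLGGT} and Lemma \ref{lem.classical}, $x'$ is $P$-ordinary for some tame level. Enlarge $S$ to contain the primes below $\Sigma$, and form $\cE\subseteq\mathfrak{X}$ at this level as in \S\ref{s.fern}. Then $x'\in\cE$.

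The image of $\mathcal{C}[1/p]$ in $\mathfrak{X}$ is irreducible and contains both $x$ and $x'$. By (i), $\rho'$ is irreducible on $G_{F(\zeta_p)}$. It remains so on $G_{F(\zeta_{p^\infty})}$, since a non-trivial self-twist would have $p$-power order dividing $n$. By Theorem \ref{thm.fern}, there is a unique component of $\mathfrak{X}$ through $x'$, and it lies in $\cE$. Hence $x\in\cE$.
\end{proof}

\end{document}
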